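\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\adj}{\operatorname{Adj}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}

\title[Durham boundary conditions and minimal annuli]
{On the sinh-Gordon and Liouville equations with Durham boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded solution of the Gauss equation of constant mean curvature (CMC) surfaces over a strip with Durham boundary conditions is of finite type. In the minimal case we bound the spectral genus, and we classify all immersed free boundary minimal annuli in the unit ball in $\R^3$. Each has a plane of symmetry and spectral genus at most $2$, and genus $2$ occurs.
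\end{abstract}

\maketitle

\section{CMC immersions and the Gauss equation}

Let $\Omega:=\R\times[-T,T]$, with coordinate $z=x+iy$ and boundary components $\partial_\pm\Omega:=\{y=\pm T\}$. A conformal CMC immersion of $\Omega$ into a space form, with constant, real, non-zero Hopf differential, induces a metric $e^{2\omega}|dz|^2$ such that
\begin{equation}\label{Gauss}
\Delta\omega+ae^{2\omega}-be^{-2\omega}=0
\end{equation}
for some real constants $a$ and $b$. If each boundary component meets a totally umbilic surface transversally at a constant angle, then $\omega$ also satisfies the {\sl Durham boundary conditions}
\begin{equation}\label{Durham}
\omega_y=A_\pm e^\omega+B_\pm e^{-\omega}\quad\text{along }\partial_\pm\Omega,
\end{equation}
where $A_\pm$ and $B_\pm$ are real constants. The case $a=b=1/4$ is the elliptic sinh-Gordon equation, which describes surfaces of mean curvature $1/2$ in $\R^3$. The case $(a,b)=(0,1)$ is the Liouville equation, which describes minimal surfaces. All solutions in this paper are real and smooth up to the boundary.

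Pinkall--Sterling \cite{PS} and Hitchin \cite{Hi} showed that doubly-periodic solutions of the sinh-Gordon equation are of finite type. Kilian--Smith \cite{KS} proved the same for singly-periodic solutions over $\Omega$ which satisfy \eqref{Durham}, and hence for free boundary CMC annuli in the ball. They left the minimal case aside. The potentials and spectral data of these solutions were subsequently studied by Kilian \cite{Ki} and Smith \cite{Sm}.

We first extend the theorem of Kilian--Smith to all values of $(a,b)$ and to all bounded solutions. We then show that in the minimal case the spectral genus has a universal bound, and that this bound leads to a complete classification.

\section{Finite type solutions}

Equation \eqref{Gauss} is the integrability condition of $d\xi=\alpha\xi$, where
\begin{equation}\label{Lax}
\alpha:=\frac12\begin{pmatrix}\omega_z&e^{-\omega}\\ \lambda e^\omega&-\omega_z\end{pmatrix}dz
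+\frac12\begin{pmatrix}-\omega_{\bar z}&-a\lambda^{-1}e^{\omega}\\ -be^{-\omega}&\omega_{\bar z}\end{pmatrix}d\bar z
\end{equation}
and $\lambda\in\C^*$ is the spectral parameter. A {\sl polynomial Killing field} is a Laurent polynomial $\Phi$ in $\lambda$, with coefficients in $C^\infty(\Omega,\mathfrak{sl}_2(\C))$, such that $d\Phi=[\alpha,\Phi]$. The solution $\omega$ is of {\sl finite type} if it has a non-zero polynomial Killing field.

For any function $N$ of $\lambda$, we write $N^\#(\lambda):=\overline{N(\bar\lambda)}$. In our gauge, Sklyanin's $K$-matrices \cite{Sk} are
\begin{equation}\label{K}
K_\pm:=\begin{pmatrix}\lambda-ab/\lambda&-2i(A_\pm+aB_\pm/\lambda)\\ 2i(B_\pm\lambda+bA_\pm)&\lambda-ab/\lambda\end{pmatrix},
\end{equation}
and the {\sl Sklyanin condition} for fields of \cite{KS} reads $K_\pm\Phi^\#=\Phi K_\pm$ along $\partial_\pm\Omega$.

\begin{theorem}\label{FiniteType}
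Let $a,b\in\R$. Every bounded solution of \eqref{Gauss} and \eqref{Durham} has a non-zero polynomial Killing field which satisfies the Sklyanin condition. Conversely, if $a,b>0$, then every solution of finite type is bounded.
\end{theorem}

\noindent{\bf Remark:} Theorem \ref{FiniteType} is proven in Section \ref{SecFinite}.
\medskip

Periodic solutions are bounded, so this contains Theorem 1 of \cite{KS} and the existence statement of its Theorem 2. For the sinh-Gordon equation, it shows that boundedness is exactly the right hypothesis. Finite type theorems are also known for bounded solutions over a cylinder without boundary \cite{HKS} and, when $a=b=0$, for Serrin ring domains \cite{CFM} and Serrin bands \cite{HM}. The last of these does not assume periodicity. All of these works use hierarchies of Jacobi fields. We use instead Sklyanin's double-row matrix, which plays the part of the second holonomy in Hitchin's argument.

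\section{Free boundary minimal annuli}

Let $X$ be a compact, non-planar, immersed minimal annulus in $\R^3$, each of whose boundary components meets a sphere transversally at a constant angle. Its Hopf differential is real along the boundary, and is thus a non-zero constant. We may therefore parametrise $X$ conformally by $\Omega/\ell\Z$ in such a way that the frame $\be_1:=e^{-\omega}X_x$, $\be_2:=e^{-\omega}X_y$ and a unit normal $\bn$ satisfy
\begin{equation}\label{Weingarten}
\bn_x=e^{-\omega}\be_1,\qquad \bn_y=-e^{-\omega}\be_2 .
\end{equation}
Then \eqref{Gauss} holds with $(a,b)=(0,1)$. If $o_\pm$ are the centres of the spheres, there are constants $A_\pm\neq0$ and $B_\pm$ such that
\begin{equation}\label{Centre}
X-o_\pm=A_\pm^{-1}(\be_2-B_\pm\bn)\quad\text{along }\partial_\pm\Omega .
\end{equation}
Since $(\be_2)_x=\omega_y\be_1$, the existence of points $o_\pm$ satisfying \eqref{Centre} is equivalent to \eqref{Durham}. The annulus has {\sl free boundary} in the unit ball when $o_+=o_-$, $A_\pm=\pm1$ and $B_\pm=0$. We lose nothing here by excluding planar annuli, since a planar free boundary surface is a covering of a disk.

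The function $q:=\omega_{zz}+\omega_z^2$ is holomorphic. We will see that $\omega$ is of finite type exactly when there is a monic polynomial $F(z,\lambda)$ in $\lambda$, holomorphic in $z$, such that
\begin{equation}\label{Hill}
p(\lambda):=F_z^2-2FF_{zz}+(4q+\lambda)F^2
\end{equation}
is independent of $z$. The least possible degree $g$ of $F$ is the {\sl spectral genus}.

\begin{theorem}\label{Genus}
Let $X$ be as above.
\begin{enumerate}
\item Its spectral genus is at most $3$.
\item If the two spheres are concentric, its spectral genus is at most $2$.
\item If the two spheres coincide, and so do the two contact angles, then $X$ is invariant under a reflection which exchanges its boundary components.
\end{enumerate}
\end{theorem}

For a monic polynomial $p$ with $2g+1$ simple real roots, let $\mathcal T(p)$ denote the $g$-dimensional torus of bounded real potentials $q$ over $\R$ which solve \eqref{Hill}, and let $k(\lambda)$ denote their common rotation number (see Section \ref{SecHill}). Suppose that $p(0)<0$. Given $q\in\mathcal T(p)$, set
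\begin{equation}\label{f}
f(x):=\frac{|F(x,0)|}{\sqrt{-p(0)}} .
\end{equation}
Let $X_q$ be the conformal minimal immersion whose restriction to $\R$ is a planar geodesic with length element $f\,dx$ and curvature $f^{-2}$.

In Section \ref{SecComb} we use an explicit conformal map to attach to each point $\tau$ of
\[
\mathcal Q:=[0,\pi/2)\times[0,\infty)
\]
a number $T_\tau>0$ and such a polynomial $p_\tau$. Its genus $g$ is the number of non-zero coordinates of $\tau$.

\begin{theorem}\label{Classification}
For all $\tau\in\mathcal Q$ and all $q\in\mathcal T(p_\tau)$, the immersion $X_q$ extends over $\R\times[-T_\tau,T_\tau]$, and both of its boundary components meet one and the same unit sphere orthogonally. It is periodic if and only if
\begin{equation}\label{Closing}
k(e)/k(0)\in\mathbb Q\quad\text{for every root $e$ of $p_\tau$},
\end{equation}
and its quotients are then free boundary minimal annuli in the unit ball. Up to congruence, every immersed free boundary minimal annulus in the unit ball arises in this way.
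\end{theorem}

\begin{theorem}\label{Sharp}
Infinitely many interior points of $\mathcal Q$ satisfy \eqref{Closing}. Each yields a one-parameter family of non-congruent free boundary minimal annuli of spectral genus $2$. None of these annuli is foliated by spherical curvature lines parallel to its boundary.
\end{theorem}

\noindent{\bf Remark:} Theorem \ref{Genus} is proven in Sections \ref{SecPhase} and \ref{SecSym}, and Theorems \ref{Classification} and \ref{Sharp} are proven in Section \ref{SecClosing}.
\medskip

The corner of $\mathcal Q$ gives the critical catenoid, which Parise--Zhu \cite{PZ} and Chodosh--Gianocca \cite{CG} recently showed to be the only embedded example. Non-rotational immersed examples were constructed by Fern\'andez--Hauswirth--Mira \cite{FHM} and by Kapouleas--McGrath \cite{KM}. Those of \cite{FHM} are foliated by spherical curvature lines and have genus $1$. The problem of classifying all immersed examples is raised in \cite{FHM}, and Theorem \ref{Classification} solves it in terms of spectral data. By way of contrast, the spectral genus of CMC tori is unbounded \cite{Ja}.

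We do not bound the genus when $a\neq0$, nor do we decide whether genus $3$ occurs in Theorem \ref{Genus}. The use of slit domains to parametrise spectra is due to Marchenko--Ostrovskii \cite{MO}.

\section{Killing fields}\label{SecKilling}

For $\Phi=\left(\begin{smallmatrix}u&t\\ s&-u\end{smallmatrix}\right)$, the equation $d\Phi=[\alpha,\Phi]$ reads
\begin{equation}\label{Killing}
\begin{aligned}
t_z&=\omega_zt-e^{-\omega}u,& t_{\bar z}&=-\omega_{\bar z}t+a\lambda^{-1}e^\omega u,\\
2u_z&=e^{-\omega}s-\lambda e^\omega t,& 2u_{\bar z}&=be^{-\omega}t-a\lambda^{-1}e^\omega s,\\
s_z&=-\omega_zs+\lambda e^\omega u,& s_{\bar z}&=\omega_{\bar z}s-be^{-\omega}u.
\end{aligned}
\end{equation}

\begin{lemma}\label{Leading}
Let $\Phi$ be a non-zero polynomial Killing field. The leading terms of $t$ and $s$ are $ce^{-\omega}\lambda^d$ and $ce^\omega\lambda^{d+1}$ for some $d\in\Z$ and some constant $c\neq0$, and $u$ has degree at most $d$. Any two polynomial Killing fields are linearly dependent over $\C(\lambda)$.
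\end{lemma}

\begin{proof}
The first two equations on the left express $u$ and $s$ in terms of $t$. Thus $t\neq0$ and, if $t_d\lambda^d$ is its leading term, then $u$ has degree at most $d$, $u_d=e^\omega(\omega_zt_d-t_{d,z})$ and $s_{d+1}=e^{2\omega}t_d$. The equations for $s_z$ and $t_{\bar z}$ now show that $e^\omega t_d$ is constant. Finally, given two fields and a point $z_0$, the upper right entry of $t^2(z_0)\Phi^1-t^1(z_0)\Phi^2$ vanishes at $z_0$ for all $\lambda$, so this field is zero.
\end{proof}

Suppose now that $(a,b)=(0,1)$. By \eqref{Killing}, $F:=e^\omega t$ is holomorphic,
\begin{equation}\label{FromF}
u=2\omega_zF-F_z,\qquad s=e^\omega(2u_z+\lambda F),
\end{equation}
and the constant $-\det\Phi$ equals the polynomial $p$ of \eqref{Hill}. Conversely, if $p$ is independent of $z$, then \eqref{FromF} defines a Killing field. The zeros of $\Phi(z,\cdot)$ do not depend on $z$, and we may divide them out. A solution of finite type therefore has a unique {\sl normalised} field: it is polynomial in $\lambda$, it vanishes for no $\lambda\in\C$, and $F$ is monic. For this field, $F$ has degree $g$ and $p$ is monic of degree $2g+1$.

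\section{The double-row matrix}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Write $\alpha=\alpha_xdx+\alpha_ydy$ and $D_\pm:=\det K_\pm$. Direct calculation gives $K_\pm^\#=\adj K_\pm$ and
\begin{equation}\label{Sklyanin}
\alpha_xK_\pm-K_\pm\alpha_x^\#=-i(\lambda-ab/\lambda)\big(\omega_y-A_\pm e^\omega-B_\pm e^{-\omega}\big)\sigma_3 .
\end{equation}
Suppose that \eqref{Durham} holds. Let $Y(z_1,z_0)$ be the matrix which sends $\xi(z_0)$ to $\xi(z_1)$ for every solution $\xi$ of $d\xi=\alpha\xi$. Given $z_\pm\in\partial_\pm\Omega$, define
\[
R_\pm(z):=Y(z,z_\pm)K_\pm Y^\#(z_\pm,z),\qquad M:=R_+R_-^\# .
\]
We call $M$ the {\sl double-row matrix}, and we denote its trace-free part by $M_0$. By \eqref{Sklyanin}, $R_\pm$ does not depend on $z_\pm$. It is holomorphic in $\lambda\in\C^*$, and entire when $a=0$. Moreover,
\begin{equation}\label{Algebra}
dR_\pm=\alpha R_\pm-R_\pm\alpha^\#,\qquad R_\pm^\#=\adj R_\pm,\qquad R_\pm R_\pm^\#=D_\pm\Id .
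\end{equation}
It follows that $dM=[\alpha,M]$ and $R_\pm M^\#=\adj(M)R_\pm$, so that
\begin{equation}\label{M0}
R_\pm(iM_0)^\#=(iM_0)R_\pm .
\end{equation}
For real $\lambda$, the maps $J_\pm\xi:=R_\pm\bar\xi$ are antilinear endomorphisms of the space of solutions, with $J_\pm^2=D_\pm$ and $J_+J_-=M$.

Let $\kappa^2=\lambda$ and $G:=\operatorname{diag}(e^{-\omega/2},\kappa e^{\omega/2})$.

\begin{lemma}\label{Asymptotics}
As $|\lambda|\to\infty$, locally uniformly in $z$,
\begin{align*}
G^{-1}R_\pm G&=\lambda\big(e^{-i\kappa(\pm T-y)\sigma_1}+O(|\kappa|^{-1}e^{|\pm T-y||\im\kappa|})\big),\\
G^{-1}MG&=\lambda^2\big(e^{-2iT\kappa\sigma_1}+O(|\kappa|^{-1}e^{2T|\im\kappa|})\big).
\end{align*}
In particular,
\begin{equation}\label{M12}
ie^\omega M_{12}=\kappa^3\big(\sin 2T\kappa+O(|\kappa|^{-1}e^{2T|\im\kappa|})\big).
\end{equation}
\end{lemma}

\begin{proof}
Set $\xi=G\eta$ and $m:=(i\omega_x+\omega_y)/2$. Then
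\[
\eta_y=\big(\tfrac{i}{2}\kappa\sigma_1+m\sigma_3+O(\kappa^{-1})\big)\eta .
\]
The further gauge $\Id+\kappa^{-1}m\sigma_2$ removes the term $m\sigma_3$. By Gronwall's inequality, transport over a vertical displacement $h$ is therefore $e^{i\kappa h\sigma_1/2}+O(|\kappa|^{-1}e^{|h\im\kappa|/2})$ in the gauge $G$. Since $G^{-1}K_\pm G=\lambda(\Id+O(\kappa^{-1}))$, the result follows on taking $z_\pm=x\pm iT$.
\end{proof}

\section{Bounded solutions are of finite type}\label{SecFinite}

Let $\omega$ be a bounded solution of \eqref{Gauss} and \eqref{Durham}. By local elliptic estimates for the Neumann problem, $d\omega$ is also bounded. Fix $z_0\in\Omega$ and set
\[
\beta_0:=\tfrac12\big(iM_{12}+(iM_{12})^\#\big)(z_0,\cdot).
\]

\begin{lemma}\label{Scalar}
Outside some disk, the zeros of $\beta_0$ are simple, and $M_0$ vanishes at each of them.
\end{lemma}

\begin{proof}
The function $\beta_0$ has the same asymptotics \eqref{M12} as $iM_{12}(z_0,\cdot)$. By Rouch\'e's theorem, for large $n$ it has exactly one zero between the circles $|\kappa|=(n\pm\frac12)\pi/2T$. This zero is real and positive, since $\beta_0$ changes sign on the corresponding interval.

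Let $\kappa$ be large and real. Along every horizontal line, $\eta_x=(\frac12\kappa\sigma_1+O(1))\eta$ uniformly. By the roughness of exponential dichotomies \cite{Co}, the solutions which are bounded as $x\to\mp\infty$ form a line $L^\pm$, spanned at each point by $\eta=(1,n^\pm)$, where $n^\pm=\pm1+O(\kappa^{-1})$. Vertical transport is bounded uniformly in $x$, so $L^\pm$ does not depend on the horizontal line chosen.

Since $K_+$ and $K_-$ are constant, $J_+$ and $J_-$ preserve both $L^+$ and $L^-$. The eigenvalues $\mu^\pm$ of $M$ on these lines therefore satisfy $|\mu^\pm|^2=D_+D_-=\mu^+\mu^-$, so that $\mu^-=\overline{\mu^+}$. Hence
\[
i\kappa e^\omega M_{12}=i\,\frac{\mu^+-\mu^-}{n^+-n^-}=-\im(\mu^+)\big(1+O(\kappa^{-1})\big).
\]
At a zero of $\beta_0$ the left-hand side has zero real part at $z_0$. Thus $\mu^+=\mu^-$, and $M$ is scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FiniteType}]
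Conjugation by $\left(\begin{smallmatrix}0&1\\ \lambda&0\end{smallmatrix}\right)$ transforms \eqref{Lax} and \eqref{K} into the corresponding objects for $(-\omega,b,a,-B_\pm,-A_\pm)$. We may thus assume that $a=0$ or $ab\neq0$.

Let $\Phi:=iM_0/\beta_0$. By Lemma \ref{Scalar}, $\Phi$ has no poles of large modulus. By Lemma \ref{Asymptotics}, it is $O(|\lambda|)$ on the circles $|\kappa|=(n+\frac12)\pi/2T$. It is therefore meromorphic at $\infty$ and, if $a=0$, it is rational.

Suppose that $ab\neq0$, and let $E:=\left(\begin{smallmatrix}0&-1\\ b&0\end{smallmatrix}\right)$. Then
\begin{equation}\label{Involution}
\alpha(ab/\lambda)=E\alpha^\#(\lambda)E^{-1},\qquad K_\pm(ab/\lambda)=-EK_\pm^\#(\lambda)E^{-1},
\end{equation}
so that $M(ab/\lambda)=EM^\#(\lambda)E^{-1}$. Thus $\beta_0(ab/\lambda)$ and the entries of $M_0(ab/\lambda)$ are linear combinations of entries of $M_0(\lambda)$ and $M_0^\#(\lambda)$. Their quotients by $\beta_0(\lambda)$ are meromorphic at $\infty$. Hence $\Phi$ is meromorphic at $0$, and is again rational.

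In both cases the poles of $\Phi$ in $\C^*$ do not depend on $z$, and the above estimates bound its orders at $0$ and $\infty$ independently of $z$. Multiplying by a real polynomial, we obtain a non-zero polynomial Killing field. It satisfies the Sklyanin condition by \eqref{M0}.

Conversely, suppose that $a,b>0$. For $|\lambda|^2=ab$, \eqref{Involution} shows that $\alpha$ preserves a fixed positive-definite hermitian form. Every polynomial Killing field is therefore bounded over $\Omega$, uniformly on this circle, and so its coefficients are bounded. By Lemma \ref{Leading}, $e^\omega$ and $e^{-\omega}$ are bounded.
\end{proof}

\section{The Sym point}

From now on $(a,b)=(0,1)$, $A_\pm\neq0$ and $E:=\left(\begin{smallmatrix}0&-1\\ 1&0\end{smallmatrix}\right)$. In particular,
\[
D_\pm=\lambda^2-4A_\pm B_\pm\lambda-4A_\pm^2
\]
has one negative and one positive root. We identify $\R^3$ with the space of trace-free hermitian matrices, with the Pauli matrices as an orthonormal basis.

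\begin{lemma}\label{Sym}
For every $z_0\in\Omega$ there is a placement of the immersion in $\R^3$ such that, at $z_0$,
\[
R_\pm=2iA_\pm\Big(\Id-\frac\lambda2\Big(o_\pm-\frac{B_\pm}{A_\pm}\Id\Big)+O(\lambda^2)\Big)E .
\]
Consequently, $M_0=2A_+A_-\lambda(o_+-o_-)+O(\lambda^2)$.
\end{lemma}

\begin{proof}
Write $Y(z,z_0)=Y_0(\Id+\lambda N+O(\lambda^2))$. Then $Y_0\in\mathrm{SU}(2)$ and $dN=\frac12e^\omega Y_0^{-1}\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)Y_0\,dz$. Let $(\be_1,\be_2,\bn):=Y_0^{-1}(\sigma_1,\sigma_2,\sigma_3)Y_0$ and $X:=2(N+\bar N^t)$. Then $dX=e^\omega(\be_1dx+\be_2dy)$ and \eqref{Weingarten} holds, so that $X$ is congruent to the given immersion.

We have $\bar Y_0=E^{-1}Y_0E$, $E\bar NE^{-1}=-\bar N^t$ and
\[
K_\pm E^{-1}=2iA_\pm\Id+i\lambda\big(\sigma_2-B_\pm\sigma_3+B_\pm\Id\big).
\]
Substituting these into the definition of $R_\pm$ and using \eqref{Centre} gives the first formula. The second follows because $E\bar o_-E^{-1}=-o_-$.
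\end{proof}

\section{The phase function}\label{SecPhase}

Let $X$ be as in Theorem \ref{Genus}, and let $\Phi$ be its normalised field, which exists by Theorem \ref{FiniteType}. By uniqueness, $\Phi$ is periodic. Moreover $iM_0=\beta\Phi$ for some entire function $\beta$.

The field $\Phi$ satisfies the Sklyanin condition. Indeed, the field of Theorem \ref{FiniteType} does so. Its zeros are symmetric about the real axis, since $D_+$ has only real roots. Its leading constant $c$ is real, since $K_+=\lambda\left(\begin{smallmatrix}1&0\\ 2iB_+&1\end{smallmatrix}\right)+O(1)$. It is thus a real multiple of $\Phi$. It follows that $R_\pm\Phi^\#=\Phi R_\pm$ over the whole of $\Omega$, and that $p$ is real. Let $\lambda_*$ be the largest real root of $p$.

\begin{lemma}\label{NoZeros}
$D_\pm>0$ over $(\lambda_*,\infty)$, and $F$ has no zeros in $\Omega\times[\lambda_*,\infty)$.
\end{lemma}

\begin{proof}
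Fix a boundary component and drop the index. For real $\lambda$, the first row of the Sklyanin condition reads
\begin{equation}\label{Row}
2A\re u=\lambda\im t,\qquad As=-\lambda\im u-(B\lambda+A)\bar t .
\end{equation}
Thus $\Gamma:=\lambda\bar t+2iA\bar u=\lambda\re t+2A\im u$ is real, and
\[
4A^2p=4A^2(u^2+st)=D|t|^2-\Gamma^2 .
\]
This proves the first assertion. If $t=0$ at a boundary point and $p\geq0$, then \eqref{Row} gives $p=-(\im u)^2$, so that $u=s=0$, which is impossible. Hence $F(\cdot,\lambda)$ has no zeros on the boundary for $\lambda\geq\lambda_*$. By the argument principle, its number of zeros in $\Omega/\ell\Z$ is independent of $\lambda\geq\lambda_*$. Since $F$ is monic, this number is zero.
\end{proof}

The next lemma is the key step. It shows that each boundary component contributes at most $\pi$ to the phase of $M$.

\begin{lemma}\label{Phase}
There is a continuous function $\theta:(\lambda_*,\infty)\to\R$ such that $M$ acts on the $\pm\sqrt p$-eigenline of $\Phi$ by $\sqrt{D_+D_-}\,e^{\mp i\theta}$, and
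\begin{equation}\label{PhaseBounds}
\limsup_{\lambda\downarrow\lambda_*}\theta\leq2\pi,\qquad \lim_{\lambda\to\infty}\big(\theta-2T\sqrt\lambda\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda>\lambda_*$, and let $\xi^\pm$ be non-zero solutions such that $\Phi\xi^\pm=\pm\sqrt p\,\xi^\pm$. By Lemma \ref{NoZeros}, $\xi_1^\pm$ has no zeros. We have
\begin{equation}\label{Eigen}
\frac{\xi^\pm_2}{\xi^\pm_1}=\frac{\pm\sqrt p-u}{t},\qquad
d\log\big(e^{\omega/2}\xi_1^\pm\big)=\frac{F_z\pm\sqrt p}{2F}\,dz .
\end{equation}
Let $z_\pm:=\pm iT$. The argument of $\xi_1^+/\xi_1^-$ increases from $z_-$ to $z_+$ by
\[
\sigma(\lambda):=\re\int_{-T}^T\frac{\sqrt{p(\lambda)}}{F(iy,\lambda)}\,dy .
\]
Since $\sqrt p$ is real, $J_+$ and $J_-$ preserve both eigenlines. Evaluating the first component at the boundary point $z_+$, or $z_-$, and dropping the index, we find that
\[
J\xi^\pm=\frac{\bar\xi_1^\pm}{\xi_1^\pm}\cdot\frac{\Gamma\mp2iA\sqrt p}{\bar t}\;\xi^\pm ,
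\]
where the coefficient is evaluated at that point. Define
\[
\delta_\pm:=\arg\big(\Gamma(z_\pm)\pm2iA_\pm\sqrt p\big)\in(-\pi,\pi),\qquad \theta:=\sigma+\delta_++\delta_- .
\]
These functions are continuous, because $A_\pm\sqrt p\neq0$. The eigenvalues $\mu^\pm$ of $M=J_+J_-$ on $\xi^\pm$ then satisfy $\mu^+/\mu^-=e^{-2i\theta}$ and $\mu^+\mu^-=D_+D_-$. This gives the stated eigenvalues up to a constant sign.

As $\lambda\to\infty$, $\Gamma\sim e^{-\omega}\lambda^{g+1}$ and $\sqrt p/F=\kappa+O(\kappa^{-1})$. Hence $\delta_\pm\to0$ and $\sigma-2T\kappa\to0$, and the sign is $+$ by Lemma \ref{Asymptotics}. As $\lambda\downarrow\lambda_*$, $\sqrt p\to0$ while $F(iy,\lambda_*)\neq0$, so that $\sigma\to0$. Since $\delta_\pm<\pi$, this proves \eqref{PhaseBounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Genus}, $(1)$ and $(2)$]
By \eqref{M12} and Rouch\'e's theorem, for large $n$ the entire function $\beta F=ie^\omega M_{12}$ has exactly $n+2$ zeros in the disk $|\kappa|<(n+\frac12)\pi/2T$. Of these, $g$ are zeros of $F$. By \eqref{PhaseBounds}, $\theta$ takes each of the values $3\pi,4\pi,\dots,n\pi$ at some positive point of this disk. At such a point $M$ is scalar, so $\beta$ vanishes. If $m$ is the order of $\beta$ at $0$, it follows that
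\[
g+m+(n-2)\leq n+2 .
\]
By Lemma \ref{Sym}, $m\geq1$, and $m\geq2$ when $o_+=o_-$.
\end{proof}

\section{The plane of symmetry}\label{SecSym}

Suppose now that the spheres coincide and that $\langle X-o,\bn\rangle$ takes the same value on both boundary components, where $o:=o_\pm$. Since $|X-o|^2$ is subharmonic, $A_+>0>A_-$. By \eqref{Centre}, $A_-=-A_+$ and $B_-=-B_+$. Thus $D_+=D_-=:D$.

\begin{lemma}\label{Even}
The function $\omega$ is even in $y$. There are real entire functions $C$ and $S$ such that
\begin{equation}\label{CS}
R_\pm=C\,\Id\mp iS\Phi\ \text{ along }\R,\qquad C^2+S^2p=D,
\end{equation}
and $C+iS\sqrt p=\sqrt D\,e^{i\theta/2}$ over $(\lambda_*,\infty)$. The zeros of $C$ are a double zero at $0$ and simple zeros $w_1<w_2<\cdots$, where $w_m$ is the unique point at which $\theta=(2m+1)\pi$.
\end{lemma}

\begin{proof}
Consider $\Sigma:=R_++R_-$ at a point of $\R$. By Lemma \ref{Asymptotics},
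\begin{equation}\label{SigmaAs}
G^{-1}\Sigma G=2\lambda\big(\cos(T\kappa)\Id+O(|\kappa|^{-1}e^{T|\im\kappa|})\big).
\end{equation}
For large $n$, $\Sigma_{11}$ therefore has exactly $n+1$ zeros in the disk $|\kappa|<n\pi/T$.

On the other hand, $\Sigma=O(\lambda^2)$ by Lemma \ref{Sym}. Since $\Sigma R_-^\#=M+D\,\Id$, the matrix $\Sigma$ also vanishes wherever $\theta$ is an odd multiple of $\pi$. By \eqref{PhaseBounds}, $\theta$ takes the $n-1$ values $3\pi,5\pi,\dots,(2n-1)\pi$ in the disk. This accounts for every zero of $\Sigma_{11}$, with multiplicity, and so $K_0:=\Sigma/\Sigma_{11}$ is entire.

By \eqref{SigmaAs}, $G^{-1}K_0G=\Id+O(\kappa^{-1})$ on the circles $|\kappa|=n\pi/T$. By Liouville's theorem, $K_0=\left(\begin{smallmatrix}1&0\\ \nu&1\end{smallmatrix}\right)$, where $\nu$ is independent of $\lambda$. Since $\Sigma^\#=\adj\Sigma$, the function $\Sigma_{11}$ is real. The identity $\Sigma R_+^\#=R_-\Sigma^\#$ thus gives $K_0R_+^\#=R_-\bar K_0$. At $\lambda=0$ this reads $K_0E=E\bar K_0$, and so $\nu=0$.

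Hence $\Sigma=2C\,\Id$ is scalar along $\R$. By \eqref{Algebra}, $\Sigma_x=\alpha_x\Sigma-\Sigma\alpha_x^\#$. The trace and trace-free parts of this equation show that $C$ is independent of $x$ and that $\omega_y=0$ along $\R$. By uniqueness for the analytic Cauchy problem, $\omega$ is even.

It follows that $R_-=R_+^\#=\adj R_+$ along $\R$, so that $\tr R_+=2C$. Adding the relations $R_\pm\Phi^\#=\Phi R_\pm$ gives $\Phi^\#=\Phi$ along $\R$. Thus $R_+$ commutes with $\Phi$, which never vanishes, and \eqref{CS} follows. Finally, $M=R_+^2$ along $\R$, so Lemma \ref{Phase} gives the formula for $C+iS\sqrt p$ up to a sign, which is fixed by \eqref{SigmaAs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Genus}, $(3)$]
Since $\omega_y=0$ along $\R$, the curve $X(\R)$ is both a geodesic and a line of curvature. It therefore lies in a plane which meets the surface orthogonally. By the Schwarz reflection principle, reflection in this plane sends $X(z)$ to $X(\bar z)$.
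\end{proof}

\section{Finite-gap potentials}\label{SecHill}

We recall some classical facts about the Hill equation $\psi''=(q+\lambda/4)\psi$; see \cite{IM,MM,JM} and Chapter 1 of \cite{GH}. Let $p$ be monic, with $2g+1$ simple real roots. The set $\{p>0\}\subset\R$ consists of $g$ bounded {\sl gaps} $I_1,\dots,I_g$ and one unbounded gap. Let $\mathcal T(p)$ be the set of smooth, bounded, real functions $q$ over $\R$ for which \eqref{Hill} holds for some real monic $F$.

\smallskip
\noindent(H1) If $q\in\mathcal T(p)$, then $F=\prod_j(\lambda-\gamma_j)$, where $\gamma_j(x)\in\bar I_j$. The points $(\gamma_j,\nu_j)$, where $\nu_j:=-F_z(\gamma_j)$, lie on the curve $\nu^2=p(\lambda)$. Their values at $x=0$ identify $\mathcal T(p)$ with the product of the $g$ ovals over the bounded gaps. The function $q-\frac12\sum_j\gamma_j$ is constant, the coefficients of $F$ extend meromorphically over $\C$, and
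\begin{equation}\label{Dubrovin}
\sum_j\gamma_j^m\,\frac{d\gamma_j}{\nu_j}=\delta_{m,g-1}\,dz,\qquad 0\leq m\leq g-1 .
\end{equation}

\noindent(H2) If a smooth, real, periodic function $q$ satisfies \eqref{Hill}, with $F$ of least degree, then $p$ has simple real roots and $q\in\mathcal T(p)$.

\smallskip
\noindent(H3) Let $\hat p$ be the monic polynomial of degree $g$ such that $\int_{I_j}\hat p/\sqrt p=0$ for all $j$. The {\sl rotation number} is
\[
k(\lambda):=\frac14\int_{\{p<0\}\cap(\lambda,\infty)}\frac{|\hat p|}{\sqrt{-p}} .
\]
If $p(\lambda)<0$, it equals the mean over $\R$ of $\sqrt{-p(\lambda)}/(2|F(x,\lambda)|)$. A potential $q\in\mathcal T(p)$ has period $\ell$ if and only if $\ell k(e)\in\pi\Z$ for every root $e$ of $p$.

\section{Comb domains}\label{SecComb}

In the rest of the paper, $D:=\lambda^2-4$. For $\tau_0,\tau_1\in[0,\pi/2)$ and $\tau_2\geq0$, let $\mathcal D(\tau_0,\tau_1,\tau_2)$ be the union of the strip $\{0<\re w<\pi\}$ and the open first quadrant, with the four slits
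\[
[0,\tau_1],\qquad \tfrac\pi2-i[0,\infty),\qquad[\pi-\tau_0,\pi],\qquad\pi+i[0,\tau_2]
\]
removed. The second slit divides the lower half of the strip into two {\sl channels}.

Let $\Theta$ be a conformal map from the upper half-plane $\HH$ onto this domain which sends $\infty$ to the end of the quadrant. Along $\R$ we meet, in this order, the preimages $e_1\leq e_2$ of $0$, the preimage $\lambda_-$ of the end of the left channel, the preimage $\lambda_0$ of $\pi/2$, the preimage $\lambda_+$ of the end of the right channel, and the preimages $e_3\leq e_4\leq e_5$ of $\pi$. We have $e_1=e_2$, $e_3=e_4$ or $e_4=e_5$ exactly when $\tau_1$, $\tau_0$ or $\tau_2$, respectively, vanishes. Once $\Theta$ is normalised, all these points depend continuously on the parameters, by Carath\'eodory's convergence theorem \cite{Po}.

\begin{lemma}\label{Midpoint}
For each $(\tau_1,\tau_2)\in\mathcal Q$ there is a unique $\tau_0$ for which $\lambda_0$ is the midpoint of $\lambda_-$ and $\lambda_+$. It is positive, and depends continuously on $(\tau_1,\tau_2)$.
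\end{lemma}

\begin{proof}
Let $\chi:=(\lambda_+-\lambda_0)/(\lambda_0-\lambda_-)$. Increase $\tau_0$ or $\tau_2$, and let $\tilde\Theta$ be the new map. Then $\phi:=\Theta^{-1}\circ\tilde\Theta$ is a non-affine self-map of $\HH$ which is real on a half-line $(-\infty,x_0)$ containing $\tilde\lambda_+$. Its Nevanlinna measure is non-zero and supported in $[x_0,\infty)$, so $\phi$ is strictly convex on this half-line. Since $\phi$ sends $\tilde\lambda_-,\tilde\lambda_0,\tilde\lambda_+$ to $\lambda_-,\lambda_0,\lambda_+$, we obtain $\tilde\chi<\chi$. In the same way, $\chi$ increases with $\tau_1$.

The argument also applies when $\tau_2$ is increased to $\infty$, the domain then being the slit strip. For $\tau_0=\tau_1=0$ this domain is symmetric, and so
\[
\chi(0,\tau_1,\tau_2)\geq\chi(0,0,\tau_2)>\chi(0,0,\infty)=1 .
\]
As $\tau_0\to\pi/2$, the entrance of the right channel closes. Seen from a fixed point of the quadrant, the harmonic measure of $(\lambda_0,\lambda_+)$ tends to zero, while those of $(-\infty,\lambda_-)$, $(\lambda_-,\lambda_0)$ and $(\lambda_+,\infty)$ stay bounded below. Thus $\chi\to0$. The result follows by continuity and strict monotonicity.
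\end{proof}

Given $\tau=(\tau_1,\tau_2)\in\mathcal Q$, choose this value of $\tau_0$, and normalise $\Theta$ so that $\lambda_0=0$ and $\lambda_\pm=\pm2$. By reflection, $\Theta/\kappa$ is holomorphic at $\infty$. We define $T_\tau>0$ by
\begin{equation}\label{ThetaAs}
\Theta=T_\tau\kappa+O(\kappa^{-1}),
\end{equation}
and we define $p_\tau$ to be $\prod_{j=1}^5(\lambda-e_j)$ with its double roots deleted.

The function $\Theta$ is real over the gaps of $p_\tau$. Elsewhere on $\R$, its real part is $\pi/2$ over $(-2,2)$, and is $0$ or $\pi$ outside $[-2,2]$. Near $\pm2$, $\Theta=\frac i2\log(\lambda\mp2)+O(1)$. At each root of $p_\tau$ the domain has a right angle, at $0$ or at $\pi$. By reflection,
\begin{equation}\label{CombCS}
C:=\sqrt D\cos\Theta,\qquad S:=\sqrt{D/p_\tau}\,\sin\Theta
\end{equation}
therefore extend to real entire functions of order $1/2$, and $C^2+S^2p_\tau=D$. Here the square roots are positive for large real $\lambda$. As in Lemma \ref{Even}, the zeros of $C$ are a double zero at $0$ and simple positive zeros $w_m$, at which $\Theta=(m+\frac12)\pi$.

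\begin{lemma}\label{Product}
Let $C$ be a real entire function of order $1/2$ whose zeros are a double zero at $0$ and a sequence of positive numbers $w_m$. Then $C^2/D$ has exactly one critical point in $(-\infty,-2)$. This point is non-degenerate and lies in $(-2\sqrt2,-2)$. Moreover, the reciprocals of the zeros of $C^2-D$ sum to zero.
\end{lemma}

\begin{proof}
By Hadamard's theorem, $C=\lambda^2W$, where $W=W(0)\prod_m(1-\lambda/w_m)$. At $\lambda=-r$, the logarithmic derivative of $C^2/D$, multiplied by $r$, is
\[
\frac{16-2r^2}{r^2-4}-2\sum_m\frac r{w_m+r}.
\]
This has negative derivative for $r>2$, tends to $+\infty$ as $r\downarrow2$, and is negative at $r=2\sqrt2$. The last assertion follows from Hadamard's theorem, since $C^2-D=4+O(\lambda^2)$.
\end{proof}

\section{The spectral data of a free boundary annulus}

\begin{lemma}\label{Necessary}
Every free boundary minimal annulus in the unit ball is congruent to a quotient of $X_q$, for some $\tau\in\mathcal Q$ and some $q\in\mathcal T(p_\tau)$, and $T=T_\tau$.
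\end{lemma}

\begin{proof}
Let $C$ and $S$ be as in Lemma \ref{Even}. Along $\R$, $q$ is real and periodic, so $q\in\mathcal T(p)$ by (H2). At $\lambda=0$, \eqref{CS} gives $2iE=-iS(0)\Phi$ along $\R$. Thus $t^2=-p(0)$ there, and $e^\omega$ is the function $f$ of \eqref{f}. The immersion is therefore $X_q$, and it remains to identify $p$ and $T$.

If $g=0$, then $f$ is constant and the annulus covers the critical catenoid. By Lemma \ref{Durham2} below, this is also the surface given by $\tau=0$. We thus suppose that $g\geq1$.

{\sl The zeros of $C^2-D$.} By \eqref{SigmaAs}, for large $n$ the function $C^2-D=-S^2p$ has $2n+3$ zeros in the disk $|\kappa|<(n+\frac12)\pi/T$. For $m\geq1$, let $v_m\in(w_m,w_{m+1})$ be the first point at which $\theta=(2m+2)\pi$. This is a zero of $S$, and $v_1,\dots,v_{n-1}$ lie in the disk. Hence $S^2p=S_1^2\tilde p$, where $S_1$ has the simple zeros $v_m$ and no others, and $\tilde p$ is monic of degree $5$.

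The quotient $\tilde p/p$ is the square of a real polynomial of degree $2-g\leq1$. The roots $e_1\leq\dots\leq e_5$ of $\tilde p$ are therefore real. They are all less than $w_1$: this holds for the roots of $p$, and $S$ has an odd number of zeros in each interval $(w_m,w_{m+1})$, because its sign alternates at the $w_m$.

Now $C^2-D$ is positive on $[-2,2]$ and near $-\infty$. By Lemma \ref{Product}, it has at least one negative zero and, by Rolle's theorem, at most two. Thus
\[
e_1\leq e_2<-2<2<e_3\leq e_4\leq e_5<w_1 .
\]

{\sl The conformal map.} Define $\Theta$ over $\HH$ by $e^{i\Theta}=(C+iS\sqrt p)/\sqrt D$, with $\Theta=\theta/2$ for large real $\lambda$. Differentiating $\cos\Theta=C/\sqrt D$ gives
\[
\Theta'=\frac{N}{D\sqrt{\tilde p}},\qquad N:=\frac{\frac12CD'-C'D}{S_1},
\]
for a suitable sign of $S_1$. Each $v_m$ is a critical point of $C^2/D$, so $N$ is entire. By \eqref{SigmaAs}, $N=O(\lambda^4)$ on the circles $|\kappa|=(n+\frac12)\pi/T$, so $N$ is a polynomial of degree at most $4$. It vanishes at $0$ and, by Rolle's theorem, at points $\zeta_1\in[e_1,e_2]$, $\zeta_2\in[e_3,e_4]$ and $\zeta_3\in[e_4,e_5]$, counted with multiplicity. Since $\Theta\sim T\kappa$,
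\[
\Theta'=\frac T2\cdot\frac{\lambda(\lambda-\zeta_1)(\lambda-\zeta_2)(\lambda-\zeta_3)}{(\lambda^2-4)\sqrt{\tilde p}} .
\]
This is a Schwarz--Christoffel formula, and we follow its boundary values from right to left. Note that $\Theta(e_j)\in\pi\Z$ for all $j$.

On $(e_5,\infty)$, $\Theta$ is increasing, and $\cos\Theta$ first vanishes at $w_1$, where $\Theta=3\pi/2$. Thus $\Theta(e_5)=\pi$. On $[e_4,e_5]$, $\Theta$ runs up a vertical slit and back to $\pi$. On $[e_3,e_4]$, it runs to the left along a horizontal slit. Since $\cos\Theta\neq0$ there, this slit is shorter than $\pi/2$, and $\Theta$ returns to $\pi$. It then descends to $\pi-i\infty$.

At each of $\pm2$, the function $e^{2i\Theta}$ has a simple zero or pole, and the sign of $\Theta'$ shows that $\re\Theta$ drops by $\pi/2$. In between, $\Theta$ rises to $\Theta(0)$ and descends again, and $\Theta(0)=\pi/2$ because $C(0)=0$. Finally, $\Theta$ rises to $\Theta(e_2)=0$, runs along a horizontal slit shorter than $\pi/2$ and back, and rises to $+i\infty$.

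The boundary values thus trace the boundary of some $\mathcal D(\tau_0,\tau_1,\tau_2)$ exactly once. By the argument principle, $\Theta$ maps $\HH$ conformally onto this domain. Since $\lambda_0=0$ and $\lambda_\pm=\pm2$, Lemma \ref{Midpoint} shows that $\Theta$ is the map associated to $\tau=(\tau_1,\tau_2)$. Hence $T=T_\tau$ and, as $p$ has simple roots, $p=p_\tau$.
\end{proof}

\section{Reconstruction}

Fix $\tau\in\mathcal Q$ and $q\in\mathcal T(p_\tau)$. Write $T:=T_\tau$ and $p:=p_\tau$, and let $C$ and $S$ be given by \eqref{CombCS}.

\begin{lemma}\label{NoPoles}
Neither $q$ nor $F$ has a pole in $\Omega$.
\end{lemma}

\begin{proof}
We may assume that $g\geq1$. Let $O$ be the complement in $\C$ of the closures of all the gaps. Let $h_j$ be the harmonic measure of $I_j$ in $O$, and let $h:=\sum_jh_j$. Then $0<h<1$ in $O$, and $h\to0$ at $\infty$.

View $O$ as one sheet of the curve $\nu^2=p$, with $\nu\sim\lambda^g\kappa$ and $\im\kappa>0$. By reflection across the gaps, $h_j$ extends to a harmonic function on the curve with values in $\R/2\Z$, equal to $-h_j$ on the other sheet. It is the imaginary part of an abelian integral $\int_\infty r_j\,d\lambda/\nu$, where $r_j$ is a real polynomial of degree less than $g$. If $\rho_j$ is the coefficient of $\lambda^{g-1}$ in $r_j$, then $h_j=\im(-2\rho_j/\kappa)+O(|\kappa|^{-3})$ near $\infty$.

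The function $\im\Theta$ extends, evenly under conjugation, to a harmonic function over $O\setminus\{\pm2\}$. It vanishes on the gaps. It has no flux across $I_j$, because $\Theta$ takes the same value at both ends of $I_j$. It is $\frac12\log|\lambda\mp2|+O(1)$ near $\pm2$, and $T\im\kappa+O(|\kappa|^{-1})$ near $\infty$. Green's identity for $h_j$ and $\im\Theta$ thus gives $2\pi T\rho_j=\pi(h_j(2)+h_j(-2))$. In particular,
\[
\rho_j>0\qquad\text{and}\qquad\varepsilon:=1-T\sum_j\rho_j>0 .
\]

For real $z$ there is one point $\gamma_i$ in each bounded gap. By \eqref{Dubrovin}, away from the poles of $F$,
\[
\sum_i\pm h_j(\gamma_i(z))\equiv1+\rho_jy\pmod 2,
\]
where the signs record the sheets. For $|y|\leq T$, the right-hand side is at distance at least $1-\rho_jT$ from $2\Z$. Hence $\sum_ih_j(\gamma_i)\geq1-\rho_jT$. Summing over $j$ gives $\sum_ih(\gamma_i)\geq g-1+\varepsilon$, so that $h(\gamma_i)\geq\varepsilon$ for every $i$. The $\gamma_i$ are therefore bounded over $\Omega$, and the result follows by (H1).
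\end{proof}

\begin{lemma}\label{Durham2}
$X_q$ extends to an immersion of $\Omega$, both of whose boundary components meet the same unit sphere orthogonally.
\end{lemma}

\begin{proof}
By \eqref{Hill}, the function \eqref{f} satisfies $f'^2-2ff''+4qf^2=-1$. Thus
\[
\psi:=\sqrt{f/2}\,\exp\Big(\frac i2\int\frac{dx}f\Big)
\]
solves $\psi''=q\psi$ along $\R$, and extends holomorphically over $\Omega$ by Lemma \ref{NoPoles}. The Wronskian of $\psi(z)$ and $\overline{\psi(\bar z)}$ has modulus $1/2$. Hence
\[
e^\omega:=|\psi(z)|^2+|\psi(\bar z)|^2
\]
defines an even solution of the Liouville equation over $\Omega$, with $e^\omega=f$ along $\R$ and $\omega_{zz}+\omega_z^2=q$. Its minimal immersion extends $X_q$.

Let $\Phi$ be the Killing field given by \eqref{FromF}. It is real along $\R$. For $z=x+iT$, define the entire function
\[
K(x,\lambda):=\big(C\,\Id-iS\Phi(z)\big)Y(z,\bar z)=Y(z,x)\big(C\,\Id-iS\Phi(x)\big)Y^\#(x,z).
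\]
The two expressions agree because $\omega$ is even, and $K_x=\alpha_xK-K\alpha_x^\#$.

For $|\lambda|$ large, $K$ sends $\xi^\pm(\bar z)$ to $(C\mp iS\sqrt p)\xi^\pm(z)$, where $\xi^\pm$ is as in \eqref{Eigen}. By \eqref{Eigen}, the vectors $G^{-1}\xi^\pm$ are proportional to $(1,\pm1+O(\kappa^{-1}))$, and their first components are multiplied by $e^{\pm iT\kappa}(1+O(\kappa^{-1}))$ in passing from $\bar z$ to $z$. By \eqref{ThetaAs},
\[
C\mp iS\sqrt p=\lambda e^{\mp iT\kappa}(1+O(\kappa^{-1})).
\]
These estimates are uniform in the argument of $\lambda$, and the exponentials cancel. Thus $G^{-1}KG=\lambda(\Id+O(\kappa^{-1}))$ and, by Liouville's theorem,
\[
K(x,\lambda)=\lambda\begin{pmatrix}1&0\\ \nu(x)&1\end{pmatrix}+K(x,0).
\]

At $\lambda=0$ we have $C=0$, $S^2p=-4$ and, by \eqref{FromF}, $\Phi(x)=\pm\sqrt{-p}\,E$. Since $Y$ is then unitary, $K(x,0)=2iAE$, where $A=\pm1$ is constant. The relation $\det K=D$ now forces $\nu=0$. Thus $K$ is independent of $x$, and is the $K$-matrix \eqref{K} with constants $(A,0)$. By \eqref{Sklyanin}, $\omega_y=Ae^\omega$ along $\partial_+\Omega$. By symmetry, $\omega_y=-Ae^\omega$ along $\partial_-\Omega$.

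By \eqref{Centre}, each boundary component meets a unit sphere orthogonally. Along $\R$ we have $R_\pm=C\,\Id\mp iS\Phi$, so that $R_++R_-=2C\,\Id=O(\lambda^2)$. By Lemma \ref{Sym}, $o_+=o_-$.
\end{proof}

\section{The closing conditions}\label{SecClosing}

\begin{proof}[Proof of Theorem \ref{Classification}]
In view of Lemmas \ref{Necessary} and \ref{Durham2}, it only remains to study periodicity. If $q$ has period $\ell$, then so do $f$ and $\omega$. In that case $X_q(\cdot+\ell)$ differs from $X_q$ by a rigid motion, which fixes the centre of the sphere by \eqref{Centre}. This motion is a rotation through the total curvature of one period of the planar geodesic. By (H3), this angle is
\[
\int_0^\ell\frac{dx}f=2\ell k(0).
\]
Again by (H3), $X_q$ thus has period $\ell$ if and only if $\ell k(0)\in\pi\Z$ and $\ell k(e)\in\pi\Z$ for every root $e$ of $p_\tau$. Such an $\ell>0$ exists if and only if \eqref{Closing} holds. The resulting annuli lie in the ball by the maximum principle.
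\end{proof}

Define $\varrho_1:=k(e_2)/k(0)$ and $\varrho_2:=k(e_3)/k(0)$. In the interior of $\mathcal Q$, condition \eqref{Closing} says that $\varrho_1$ and $\varrho_2$ are rational. Note that $\varrho_2\geq0$, with equality exactly when $\tau_2=0$.

\begin{lemma}\label{Frequencies}
The functions $\varrho_1$ and $\varrho_2$ are continuous over $\mathcal Q$. Moreover, $\varrho_1(0,0)<2$, and $\varrho_1(\tau_1,0)\to2$ as $\tau_1\to\pi/2$.
\end{lemma}

\begin{proof}
The $e_j$ are continuous, and $e_3<e_4$. In the interior of $\mathcal Q$, $\hat p=(\lambda-d_1)(\lambda-d_2)$, where $d_1\in(e_1,e_2)$, and $d_2$ is the barycentre of the measure $|\lambda-d_1|\,d\lambda/\sqrt{p}$ on $(e_3,e_4)$. If $e_2-e_1\to0$, then $d_1$ tends to the double root. If $e_5-e_4\to0$, this measure concentrates at $e_4$. Then $d_2$ tends to the double root, and the contribution of $[e_4,e_5]$ to $k$, which is $O(e_5-d_2)$, tends to zero. In both cases the density of $k$ converges to that of the limiting polynomial, and continuity follows.

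At $\tau=0$, $k=\frac12\sqrt{e_3-\lambda}$, and $e_2$ is the critical point of Lemma \ref{Product}. Thus $\varrho_1^2=1+|e_2|/e_3<1+\sqrt2<4$.

Now let $\tau_2=0$, and write $C=\lambda^2W$ as in Lemma \ref{Product}. At the preimage $\zeta_1<-2$ of the tip of the slit $[0,\tau_1]$, we have $C^2/D=\cos^2\tau_1$ and $\lambda^4/D\geq16$. Hence
\[
|W(0)|\leq|W(\zeta_1)|\leq\tfrac14\cos\tau_1 .
\]
The zeros of $C^2-D$ are real, and the only negative ones are $e_1,e_2<-2$. By Lemma \ref{Product}, the reciprocals of the positive zeros sum to less than $1$. There is such a zero in $(0,w_1)$ and in each $(w_m,w_{m+1})$, so that $\sum_m1/w_m<1$. Therefore $|W(\lambda)|\leq\frac14e^{|\lambda|}\cos\tau_1$.

As $\tau_1\to\pi/2$, it follows that $C^2-D\to4-\lambda^2$ locally uniformly. By Hurwitz's theorem, $e_2\to-2$, $e_3\to2$ and $e_1\to-\infty$. Here $\hat p=\lambda-d$, where $d$ is the barycentre of the measure $\sqrt{|e_1|/p}\,d\lambda$ on $(e_1,e_2)$. The total mass of this measure diverges, while its mass on each bounded set remains bounded. Thus $d\to-\infty$. Once normalised, the density of $k$ on $(e_2,e_3)$ therefore converges to the arcsine law on $(-2,2)$. This law is symmetric about $0$, and so $\varrho_1\to2$.
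\end{proof}

\begin{lemma}\label{Spherical}
If the curves $x\mapsto X_q(x+iy)$ are all spherical or planar, then $g\leq1$.
\end{lemma}

\begin{proof}
We may assume that $f$ is not constant. By Joachimsthal's theorem, for small $y$ we have $\omega_y=A(y)e^\omega+B(y)e^{-\omega}$, where $A$ and $B$ are smooth and vanish at $0$. Let $A_1$ and $B_1$ be their derivatives at $0$. Along $\R$, the Liouville equation becomes $\omega_{xx}=f^{-2}-A_1f-B_1f^{-1}$. Thus, for some constant $c$,
\[
f'^2=-2A_1f^3+cf^2+2B_1f-1\qquad\text{and}\qquad q=\tfrac c4-A_1f .
\]
It follows that $q'''=(6q-c')q'$ for some constant $c'$. Then $F=\lambda-2q+c'$ makes \eqref{Hill} independent of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
By Lemma \ref{Frequencies}, there are $0<s<s'<\pi/2$ and $\varepsilon>0$ such that
\[
m:=\max_{\{s\}\times[0,\varepsilon]}\varrho_1\ <\ m':=\min_{\{s'\}\times[0,\varepsilon]}\varrho_1 .
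\]
The function $\varrho_2$ vanishes on $[s,s']\times\{0\}$, and has a positive minimum $m''$ on $[s,s']\times\{\varepsilon\}$. By the Poincar\'e--Miranda theorem, $(\varrho_1,\varrho_2)$ takes every value in $(m,m')\times(0,m'')$ on the rectangle $[s,s']\times(0,\varepsilon]$. Infinitely many interior points $\tau$ of $\mathcal Q$ thus satisfy \eqref{Closing}.

For such a $\tau$, every point $q$ of the $2$-torus $\mathcal T(p_\tau)$ yields a free boundary annulus. Since $p_\tau$ has simple roots, the field \eqref{FromF} never vanishes. It is therefore the normalised field, and the spectral genus is $2$. Two of these annuli can only be congruent if their potentials differ by a substitution $x\mapsto\pm x+x_0$. Since the orbits of translation in $\mathcal T(p_\tau)$ are closed curves, a generic short arc transverse to them gives a one-parameter family of non-congruent annuli. The last assertion follows from Lemma \ref{Spherical}.
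\end{proof}

\begin{thebibliography}{99}

\bibitem{CFM} A. Cerezo, I. Fern\'andez and P. Mira, \emph{On the classification of Serrin planar domains}, arXiv:2601.09649.

\bibitem{CG} O. Chodosh and M. Gianocca, \emph{Free boundary minimal surfaces of genus zero}, arXiv:2609.13054.

\bibitem{Co} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem{FHM} I. Fern\'andez, L. Hauswirth and P. Mira, \emph{Free boundary minimal annuli immersed in the unit ball}, Arch. Ration. Mech. Anal. \textbf{247} (2023); arXiv:2208.14998.

\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton equations and their algebro-geometric solutions, Vol. I}, Cambridge University Press, 2003.

\bibitem{HKS} L. Hauswirth, M. Kilian and M. U. Schmidt, \emph{Finite type minimal annuli in $\mathbb S^2\times\R$}, arXiv:1210.5606.

\bibitem{HM} L. Hauswirth and P. Mira, \emph{All Serrin bands are unduloidal}, arXiv:2610.20581.

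\bibitem{Hi} N. J. Hitchin, \emph{Harmonic maps from a $2$-torus to the $3$-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{IM} A. R. Its and V. B. Matveev, \emph{Schr\"odinger operators with finite-gap spectrum and $N$-soliton solutions of the Korteweg--de Vries equation}, Theoret. and Math. Phys. \textbf{23} (1975), 343--355.

\bibitem{Ja} C. Jaggy, \emph{On the classification of constant mean curvature tori in $\R^3$}, Comment. Math. Helv. \textbf{69} (1994), 640--658.

\bibitem{JM} R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Free boundary minimal annuli immersed in the unit $3$-ball}, arXiv:2212.09680.

\bibitem{Ki} M. Kilian, \emph{On constant mean curvature surfaces satisfying integrable boundary conditions}, arXiv:2412.05068.

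\bibitem{KS} M. Kilian and G. Smith, \emph{On the elliptic sinh-Gordon equation with Durham boundary conditions}, arXiv:2003.11501.

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of Hill's operator}, Math. USSR-Sb. \textbf{26} (1975), 493--554.

\bibitem{MM} H. P. McKean and P. van Moerbeke, \emph{The spectrum of Hill's equation}, Invent. Math. \textbf{30} (1975), 217--274.

\bibitem{PZ} D. Parise and J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Sk} E. K. Sklyanin, \emph{Boundary conditions for integrable equations}, Funct. Anal. Appl. \textbf{21} (1987), 164--166.

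\bibitem{Sm} G. Smith, \emph{On the elliptic sinh-Gordon equation with integrable boundary conditions II -- Baker--Akhiezer theory}, arXiv:2412.07896.

\end{thebibliography}

\end{document}
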